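# Local Statistics, Convex Programming, and Robust Graph Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the graph matching problem we see two correlated random graphs, one with its vertices permuted, and must recover the permutation. We give polynomial-time algorithms that succeed even after an adversary rewires a small constant fraction of the vertices. To our knowledge, no efficient algorithm with this guarantee was known in either of the two models we study.

For Erdős–Rényi graphs of constant average degree, one linear program of size $O(n^2)$ succeeds throughout the regime where the problem is conjectured to be tractable without an adversary. At large degree this regime extends down to Otter's threshold. The program matches essentially the whole 2-core of the intersection graph. We show that, for correlation below one, no estimator can reliably match more.

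For dense graphs and Wigner matrices, a semidefinite program succeeds at every constant correlation. The previous guarantee tolerated corruption of a principal submatrix on $o(n/\log^{20}n)$ indices.

## 1 Introduction

Graph matching is a basic inference problem with applications to network de-anonymization and computer vision. Its standard average-case model is the *correlated Erdős–Rényi pair* [PG11]. Fix an average degree $d$ and a correlation $s\in(0,1]$. Independently, each pair of vertices in $[n]$ is an edge of both $G$ and $G^\circ$ with probability $ds/n$, of $G$ alone with probability $d(1-s)/n$, and of $G^\circ$ alone with probability $d(1-s)/n$. We observe $G$ and $G'=\pi(G^\circ)$, where $\pi$ is a hidden uniform permutation.

This problem is believed to have a computational phase transition. Efficient algorithms match a constant fraction of the vertices whenever an associated testing problem on trees is solvable [GM20, GLM24]. For large $d$, the transition occurs at $s^2=\alpha$, where $\alpha\approx0.338$ is Otter's tree-counting constant [GMS24, MWXY23]. There is low-degree evidence of hardness below this point [DDL25].

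The algorithms that reach the threshold examine neighborhoods or subtrees whose size grows with $n$. If a constant fraction of the vertices is corrupted, almost all of these structures meet a corrupted vertex, and the analyses no longer apply. Ameen and Hajek [AH24] studied matching with corrupted vertices, but their guarantees are for estimators based on exhaustive search. Li [Li25] gave an efficient algorithm for dense Gaussian matrices with a vanishing fraction of corrupted indices. Can an efficient algorithm tolerate a constant fraction? If so, must it give up the threshold?

Banks, Mohanty and Raghavendra [BMR21] answered the corresponding questions for detecting communities. They replaced walks of logarithmic length by statistics of large constant radius, and combined these in a convex program where every vertex has bounded weight. We carry this idea over to graph matching, and find that a sufficiently small constant fraction of corruptions does not move the threshold.

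## 2 Main Results

A *matching* is a subset of $[n]^2$ with at most one pair in each row and column. A pair $(i,j)$ is *correct* if $j=\pi(i)$.

**Definition 2.1 (Corruption).** A *$\rho$-corruption* of a pair of graphs, or of symmetric matrices, is obtained by choosing at most $\rho n$ indices in each and changing their rows and columns arbitrarily, keeping symmetry. The choices may depend on both inputs and on $\pi$.

This includes changing any $\rho n$ edges in each graph.

**The Sparse Model.** The neighborhoods of a correct pair converge to the following pair of rooted trees $(T,T')$. Start with a *common tree*, a Galton–Watson tree with $\mathrm{Poi}(ds)$ offspring. To form $T$, give each of its vertices $\mathrm{Poi}(d(1-s))$ further children, each the root of an independent $\mathrm{Poi}(d)$ Galton–Watson tree. Form $T'$ from the same common tree with fresh randomness.

Let $\mathcal P$ be the law of $(T,T')$ as a pair of unlabelled rooted trees. Let $\mathcal Q$ be the law of two independent $\mathrm{Poi}(d)$ trees.

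**Definition 2.2.** The parameters $(d,s)$ are *testable* if $\mathcal P$ is not absolutely continuous with respect to $\mathcal Q$.

Equivalently, there are finite-depth tests whose error under $\mathcal Q$ tends to zero while their power under $\mathcal P$ stays bounded below. This is the condition of [GLM24], conjectured to describe the tractable regime. Ganassali, Massoulié and Semerjian [GMS24] proved that it holds for all sufficiently large $d$ if $s^2>\alpha$, and for no $d$ if $s^2\le\alpha$.

Let $K$ be the 2-core of $G\cap G^\circ$, its largest subgraph of minimum degree at least two. Put $M^*=\{(i,\pi(i)):i\in K\}$. We will see that testability forces $ds>1$, so $K$ has linear size.

**Theorem 2.3.** *Let $(d,s)$ be testable and $\epsilon>0$. There are $\rho>0$ and an algorithm, which solves one linear program of size $O(n^2)$, with the following property. With high probability, on every $\rho$-corruption of $(G,G')$, it returns a matching $M$ with*
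$$|M\,\triangle\,M^*|\le\epsilon n.$$
*Moreover, with high probability, thresholding the value of the program distinguishes every $\rho$-corruption of $(G,G')$ from every $\rho$-corruption of two independent $\mathcal G(n,d/n)$ graphs.*

The exponent of the running time does not depend on the distance to the threshold. The 2-core is also the right target, since matching more of the graph forces a linear number of mistakes.

**Theorem 2.4.** *Let $s<1$, $ds>1$ and $\epsilon>0$. There is a constant $C$ such that, for large $n$, every matching $M$ computed from the uncorrupted pair, in any amount of time, satisfies*
$$\mathbb E\,\#\{\text{correct pairs in }M\setminus M^*\}\le C\,\mathbb E\,\#\{\text{incorrect pairs in }M\}+\epsilon n.$$

The case $s=1$ solves *robust graph isomorphism* on sparse random graphs. In the worst case, this problem is hard under Feige's random 3XOR hypothesis [OWWZ14].

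**Corollary 2.5.** *For $d>1$ and $\epsilon>0$ there are $\rho>0$ and a polynomial-time algorithm for which the following holds with high probability over $G\sim\mathcal G(n,d/n)$. Given $G$ and any graph obtained from it by changing at most $\rho n$ edges and permuting the vertices, the algorithm finds a bijection under which the two graphs differ in at most $\epsilon n$ edges.*

**The Dense Model.** Let $A,B^\circ$ be symmetric matrices with zero diagonal. The pairs $(A_{ij},B^\circ_{ij})_{i<j}$ are independent copies of a fixed subgaussian pair with means $0$, variances $1$ and correlation $s>0$. We observe $A$ and $B=\pi(B^\circ)$. This covers correlated Gaussian Wigner matrices and, after standardization, correlated $\mathcal G(n,p)$ graphs with $p$ constant.

**Theorem 2.6.** *For every such model and every $\epsilon>0$ there are $\rho>0$ and a polynomial-time algorithm that, with high probability, returns on every $\rho$-corruption a matching with at least $(1-\epsilon)n$ correct pairs. If in addition no row has more than $\rho n$ altered entries, then $\pi$ can be recovered exactly.*

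The last assertion covers corruption of a $\rho n\times\rho n$ principal submatrix, which [Li25] handled for $\rho=o(1/\log^{20}n)$.

**Future Work.** We do not treat average degrees between $\omega(1)$ and $o(n)$. We also do not determine the largest tolerable $\rho$. Hardness outside the testable regime remains conjectural.

**Related Work.** Information-theoretic thresholds for matching were established in [WXY22, DD23]. Ding and Du [DD23] search exhaustively for a dense common subgraph, and our linear program is a tractable relative of their estimator. The quadratic relaxation of [FMWX23] is known to succeed when $1-s$ is inverse polylogarithmic. Ding and Li [DL25] reached every constant correlation for uncorrupted Wigner matrices, by guessing a constant number of correct pairs and then iterating. For community detection, the robust test of [BMR21] was followed by robust recovery algorithms [DdNS21, MRW24, HHMRS26].

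## 3 Technical Overview

**Notation.** *With high probability* (w.h.p.) means with probability $1-o(1)$ as $n\to\infty$, all other parameters being fixed. We write $\|\cdot\|$ for the operator or Euclidean norm, $W[S,S']$ for a submatrix, and $W[S]=W[S,S]$. A *fractional matching* is a nonnegative array $(x_{ij})$ whose row and column sums are at most one. Our algorithms may break ties arbitrarily, so in analyzing them we take $\pi$ to be the identity.

### 3.1 What Local Statistics Can Do

A statistic of constant size cannot identify the partner of a vertex. Even with a small false positive rate $\delta$, it leaves about $\delta n^2$ candidate pairs, of which at most $n$ are correct.

The correct pairs, however, support one another. Join $(i,j)$ to $(i',j')$ when $ii'$ is an edge of $G$ and $jj'$ is an edge of $G'$. The correct pairs then span a copy of $K$, which has linearly more edges than vertices. We show that once a constant-depth test has filtered these links, incorrect pairs span barely more links than vertices. This gap is visible to a densest-subgraph linear program. In the dense model, the analogous statement is that restricting $A\otimes B$ to the candidates leaves one large eigenvalue and makes all others small.

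### 3.2 Where Robustness Comes From

An adversary can create a dense structure on $\rho^2n^2$ incorrect pairs, far larger than the planted one. We therefore optimize over fractional matchings, which put mass at most $\rho n$ on any $\rho n$ rows. After truncation, a corrupted vertex affects only boundedly many other rows, because the test has constant depth. The objective thus moves by a small multiple of $n$. As in [BMR21], the probabilistic estimates are needed only for the uncorrupted input.

Section 4 treats the dense model, where the local test is simplest. Section 5 proves Theorem 2.3, and Section 6 proves Theorem 2.4. Corollary 2.5 is proved in the appendix.

## 4 An SDP for the Dense Model

In this section, $C$ and $O(\cdot)$ hide constants that depend only on the law of the entries. Fix a small $\delta>0$ and put $\kappa=\sqrt{\delta\log(e/\delta)}$.

We use two standard facts about a symmetric matrix $W$ with i.i.d. centered entries above the diagonal. First, if the entries have variance one and finite fourth moment, then $\|W\|\le3\sqrt n$ w.h.p. [BY88]. Second, for subgaussian entries, a net argument [Ver18, §4.4] and a union bound over supports give
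$$\mathbb P\Big[\max_{|S|,|S'|\le\delta n}\|W[S,S']\|>C(\kappa\sqrt n+u)\Big]\le2e^{-u^2}\qquad(u\ge0,\ 0<\delta\le1).\tag{1}$$

### 4.1 Truncation

We begin with a version of the spectral filter from robust statistics. A similar cleaning step appears in [Li25].

**Lemma 4.1.** *Suppose $\|A\|\le3\sqrt n$, and $\tilde A$ differs from $A$ only in the rows and columns of a set $Z$. Given $\tilde A$, one can efficiently zero out at most $9|Z|$ rows and the corresponding columns so that the result has norm at most $9\sqrt n$.*

*Proof.* Give each index a score, initially zero. While the current matrix has norm $\lambda>9\sqrt n$, take a unit eigenvector $v$ whose eigenvalue has modulus $\lambda$. Raise the scores at rates $v_i^2$ until a new score reaches one, and zero out every index with score one. There are at most $n$ rounds.

Splitting $v$ into its parts on and off $Z$ gives $\lambda\le3\sqrt n+2\lambda\|v_Z\|$, so $\|v_Z\|^2\ge1/9$. Hence $Z$ always holds at least a ninth of the total score. The total is therefore at most $9|Z|$. ∎

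Apply this to both inputs, obtaining $\hat A,\hat B$, and put $N=\hat A\otimes\hat B$. Then $\|N\|\le81n$. Outside the rows and columns of a set $D$ with $|D|\le20\rho n$, we have $\hat A=A$ and $\hat B=B$.

Suppose $Y\succeq0$ is indexed by $[n]^2$ and its diagonal is a fractional matching. Let $\Pi$ be a coordinate projection that discards at most $4\delta n$ of the trace of $Y$. Since $N-\Pi N\Pi=(I-\Pi)N+\Pi N(I-\Pi)$, Cauchy–Schwarz gives
$$|\langle Y,N-\Pi N\Pi\rangle|\le2\|N\|\sqrt{n\cdot4\delta n}=O(\kappa)n^2.\tag{2}$$

### 4.2 The Spectral Norm Bound

Let $v\in\mathbb R^{[n]^2}$ now denote the indicator of the diagonal pairs $(i,i)$.

**Proposition 4.2.** *Let $\mathcal C\subset[n]^2$ be a deterministic set with at most $\delta n$ pairs in each row. With probability $1-o(1)$, uniformly in $\mathcal C$,*
$$\big\|(A\otimes B-s\,vv^T)[\mathcal C]\big\|\le C\kappa n.$$

*Proof.* For an unordered pair $e$, let $E_e$ be the adjacency matrix of the single edge $e$. Then $A\otimes B=\sum_{e,f}A_eB_f\,E_e\otimes E_f$.

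Consider first the terms with $e=f$. On diagonal pairs they act as the matrix $(A_{ii'}B_{ii'})$, which w.h.p. is within $O(\sqrt n)$ of $s$ times the all-ones matrix. On the other pairs they exchange $(i,j)$ and $(j,i)$, with weights that are w.h.p. $O(\log n)$. These terms thus sum to $s\,vv^T$ up to an error of norm $o(n)$.

Let $X$ be the sum of the terms with $e\ne f$, restricted to $\mathcal C$, and let $q=2\lceil\log n\rceil$. We use standard decoupling [Ver18, §6.1]. For a uniformly random set $J$ of unordered pairs, $X$ is four times the average of the sum over $e\in J$, $f\notin J$. In each such sum, $B$ may be replaced by a copy $B'$ independent of $A$. Jensen's inequality lets us restore the omitted terms, and then replace $A$ by $\bar A=A-A'$, where $A'$ is another independent copy. Hence
$$\mathbb E\|X\|^q\le4^q\,\mathbb E\operatorname{tr}\big((\bar A\otimes B')[\mathcal C]\big)^q.$$

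The last matrix has blocks $\bar A_{ii'}B'[\mathcal C_i,\mathcal C_{i'}]$, where $\mathcal C_i$ is row $i$ of $\mathcal C$. Let $b$ be the largest norm of the matrices $B'[\mathcal C_i,\mathcal C_{i'}]$. Expand the trace over closed walks of block indices. The entries of $\bar A$ are independent and symmetrically distributed, so all their mixed moments are nonnegative. Therefore
$$\mathbb E\|X\|^q\le4^q\,n\,\mathbb Eb^q\;\mathbb E\operatorname{tr}\bar A^q\le4^qn^2\,\mathbb Eb^q\;\mathbb E\|\bar A\|^q\le(C\kappa n)^q,$$
where the last step uses (1) twice. Markov's inequality finishes the proof. ∎

### 4.3 Recovery

The algorithm guesses $k=O_\delta(1)$ correct pairs, as in [DL25]. The effect is the same as that of guessing a few vertices of a planted clique [AKS98].

**Definition 4.3.** Given *seeds* $(u_1,u_1'),\dots,(u_k,u'_k)$, a pair $(i,j)$ of non-seed indices is a *candidate* if $\sum_l\hat A_{iu_l}\hat B_{ju'_l}\ge sk/2$. The *matching SDP* maximizes $\langle Y,N\rangle$ over matrices $Y\succeq0$ that are supported on the candidates and whose diagonal $x$ is a fractional matching. Its *rounding* is the matching $\{(i,j):x_{ij}>1/2\}$.

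We solve this program for all $n^{2k}$ choices of seeds, and return the rounding $M$ with the largest *score* $1_M^TN1_M$.

*Proof of Theorem 2.6.* **Good seeds exist.** Take $\lfloor n/k\rfloor$ disjoint blocks of $k$ indices. For a block $U$, let $\mathcal C_U$ be the candidate set computed from the uncorrupted matrices with seeds $(u,u)$, $u\in U$. By Chebyshev's inequality, we can choose $k$ so that an off-diagonal pair is included with probability at most $\delta^2/2$, and a non-seed diagonal pair is omitted with probability at most $\delta/2$.

These events are independent for pairs with no common index. So w.h.p. $|\mathcal C_U|\le\delta^2n^2$ and at most $\delta n$ diagonal pairs are missing. Call a row *bad* if it misses its diagonal pair or has more than $\delta n$ pairs. There are then at most $2\delta n$ bad rows.

The set $\mathcal C_U$ is independent of the entries outside the rows and columns of $U$. Hence Proposition 4.2 applies to $\mathcal C_U$ with its bad rows removed. Call $U$ *good* if this bound holds and there are at most $2\delta n$ bad rows. Each block is good with probability $1-o(1)$, so w.h.p. at least half are good. If $20\rho\le\min(\delta,1/(3k))$, then whatever the corruption, some good block $U$ avoids $D$.

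**Good seeds give an accurate rounding.** Let $\Pi$ project onto the pairs of $\mathcal C_U$ that avoid $D$ and the bad rows, and put $w=\Pi v$. Then $\|w\|^2\ge(1-3\delta)n$. The algorithm's candidates agree with $\mathcal C_U$ on pairs avoiding $D$, so $\Pi$ discards at most $4\delta n$ of the trace of any feasible $Y$. By (2) and Proposition 4.2,
$$\langle Y,N\rangle=s\,w^TYw\pm O(\kappa)n^2.$$
Since $ww^T$ is feasible, an optimal $Y$ satisfies
$$(1-O(\kappa))n^2\le w^TYw\le n\sum_ix_{ii}.$$
Its rounding therefore has $(1-O(\kappa))n$ correct pairs.

**The score selects an accurate rounding.** Fix a matching $M$ with $f(M)$ correct pairs. The quantity $1_M^T(A\otimes B)1_M$ has mean $sf(M)^2+O(n)$. It is a sum of subexponential terms $2A_eB_{M(e)}$ whose dependency graph has maximum degree two, so the terms split into three independent families. By Bernstein's inequality, it deviates from its mean by more than $n^{7/4}$ with probability $e^{-\Omega(n^{3/2})}$.

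There are at most $(n+1)^n$ matchings, so w.h.p. no matching has such a deviation. Discarding the pairs that meet $D$ and using (2), we find that every matching has score $sf(M)^2\pm O(\kappa)n^2$. The selected matching thus has $f(M)\ge(1-O(\kappa))n$. Taking $\delta$ small proves the first assertion.

**Exact recovery.** Let $\psi$ clip its argument to $[-L,L]$, with $L$ large enough that $\operatorname{Cov}(\psi(A_{12}),\psi(B_{12}))\ge s/2$. By Hoeffding's inequality, w.h.p. the sum $\sum_l\psi(A_{il})\psi(B_{jl})$ is larger by at least $sn/3$ at $j=i$ than at any $j\neq i$, for every $i$.

From the corrupted inputs $\tilde A,\tilde B$, compute $\sum_{(l,l')\in M}\psi(\tilde A_{il})\psi(\tilde B_{jl'})$. If each row has at most $\rho n$ altered entries, this differs from the preceding sum by $O(L^2(\epsilon+\rho))n$. For small $\epsilon$ and $\rho$, its maximizer over $j$ is $i$. ∎

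## 5 The Sparse Model

Assume throughout that $(d,s)$ is testable. Let $\mathsf S$ be the event that the common tree is infinite, and let $\zeta$ be its probability.

### 5.1 Local Statistics

Our first lemma says that $\mathsf S$ can be recognized at constant depth. The zero–one law behind it appears in [GLM24], and we include a short proof.

**Lemma 5.1.** *We have $ds>1$. For every $\delta>0$ there are a depth $t$ and a finite set $\mathcal A$ of pairs of rooted trees of depth at most $t$ such that, viewing $\mathcal A$ as an event about the first $t$ levels,*
$$\mathcal Q(\mathcal A)\le\delta\qquad\text{and}\qquad\mathbb P(\mathcal A\,\triangle\,\mathsf S)\le\delta\ \text{ in the correlated model}.$$

*Proof.* By the Lebesgue decomposition, some $\mathcal Q$-null set $\mathcal N$ maximizes $p=\mathcal P(\mathcal N)$. Testability means $p>0$.

Suppose the common tree has no vertex at depth $h$. Given the first $h$ levels, the subtrees rooted at depth $h$ are then independent $\mathrm{Poi}(d)$ trees, as they are under $\mathcal Q$. Also, $\mathcal Q$ charges every possible pair of first $h$ levels. Hence $\mathcal N\subset\mathsf S$ almost surely. In particular $0<p\le\zeta$ and $ds>1$.

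Now consider the event that some child of the root of $T$ and some child of the root of $T'$ carry a pair of subtrees in $\mathcal N$. This event is $\mathcal Q$-null. Using only common children shows that its $\mathcal P$-probability is at least $1-e^{-dsp}$. Maximality gives $p\ge1-e^{-dsp}$, which forces $p\ge\zeta$. Thus $\mathcal N=\mathsf S$ almost surely.

Finally, approximate $\mathcal N$ in the measure $\mathcal P+\mathcal Q$ by a finite-depth event, and approximate that countable set by a finite subset. ∎

We use the following standard facts about the union graph $U=G\cup G^\circ$, with each edge marked by the graphs containing it.

**Fact 5.2** ([vdH24]; [JL07] for the core). *The marked graph $U$ converges locally in probability to the marked tree of Section 2, and the empirical moments of its degrees converge. The two sides of a uniformly chosen common edge converge to independent copies of that tree. Moreover, in probability,*
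$$|K|/n\to\mathbb P[\mathrm{Poi}(ds\zeta)\ge2],\qquad|E(K)|/n\to ds\zeta^2/2.$$

In particular,
$$(|E(K)|-|K|)/n\to\gamma:=\tfrac12\,\mathbb E(\mathrm{Poi}(ds\zeta)-2)_+>0.$$

Every edge of $K$ extends to a non-backtracking walk of $h$ common edges in each direction. The limiting number of common edges per vertex with this property decreases to $ds\zeta^2/2$ as $h\to\infty$. So local convergence still holds when the edges of $K$ are marked, and in the limit they become the edges of bi-infinite common paths.

In the limit tree, each vertex on such a path is almost surely at finite distance from a vertex with three infinite common branches. Hence for every $\beta>0$ and all large enough $\ell$, w.h.p.
$$\text{all but }\beta n\text{ vertices of }K\text{ are within distance }\ell\text{ in }K\text{ of a vertex of }K\text{-degree at least }3.\tag{3}$$

### 5.2 The Linear Program

For an edge $ii'$ of a graph $H$, let $T_H(i\to i')$ be the depth-$t$ tree of non-backtracking walks from $i'$ whose first step avoids $i$.

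**Definition 5.3 (Pair Graph).** Let $H,H'$ be graphs on $[n]$. A *link* is a set $\{(i,j),(i',j')\}$ with $ii'\in E(H)$ and $jj'\in E(H')$. It *passes* if
$$\big(T_H(i\to i'),T_{H'}(j\to j')\big)\in\mathcal A\quad\text{and}\quad\big(T_H(i'\to i),T_{H'}(j'\to j)\big)\in\mathcal A.$$
Two distinct links from $(i,j)$, to $(i',j')$ and to $(i'',j'')$, *clash* if $i'=i''$ or $j'=j''$. The *pair graph* $\Gamma(H,H')$ has vertex set $[n]^2$. Its edges are the passing links that clash with no other passing link.

Since clashes are removed, both coordinate maps are locally injective: distinct links at a pair use distinct edges of $H$ and distinct edges of $H'$.

The algorithm has parameters $t,\mathcal A,\Delta,\eta$ and three steps.

1. **Truncate.** In each input graph, while some vertex has degree above $\Delta$, select it and $\Delta+1$ of its neighbors, and delete all edges meeting this star. Call the results $H,H'$, and let $\Gamma=\Gamma(H,H')$.
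2. **Optimize.** Find a fractional matching $x$ maximizing
$$\Phi(x)=\sum_{\{a,b\}\in E(\Gamma)}\min(x_a,x_b)-(1+2\eta)\sum_{a\in[n]^2}x_a.$$
3. **Round.** Return $M=\{a:x_a>1/2\}$.

There are $O(n^2)$ links, so with one auxiliary variable per link, Step 2 is a linear program of size $O(n^2)$. It is a penalized form of Charikar's densest-subgraph program [Cha00] with matching constraints added.

We first analyze $\Gamma_0=\Gamma(G,G')$, built from the uncorrupted and untruncated graphs. From now on, $t$ and $\mathcal A$ are those given by Lemma 5.1 for a parameter $\delta$.

### 5.3 Correct Pairs

A *core link* is a link $\{(i,i),(i',i')\}$ with $ii'\in E(K)$.

**Proposition 5.4.** *W.h.p., the set of edges of $\Gamma_0$ meeting the diagonal differs from the set of core links in at most $5d^2\delta n$ elements.*

*Proof.* We count three kinds of discrepancy using Fact 5.2.

First, a common edge may pass without being in $K$, or lie in $K$ without passing. In the limit tree, this requires $\mathcal A\triangle\mathsf S$ to occur on one of its two sides. There are at most $(ds\delta+o(1))n$ such edges.

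Second, a link from $(i,i)$ to $(i',j')$ with $i'\neq j'$ may pass. In the limit, the root has on average $d^2$ such pairs of neighbors, and the two trees beyond them have law $\mathcal Q$. There are at most $(d^2\delta+o(1))n$ such passing links.

Third, a passing core link may be removed by a clash. It can clash only with a link of the second kind, and each of those clashes with at most two core links.

The total is at most $((d+3d^2)\delta+o(1))n$, and $d>1$. ∎

### 5.4 Incorrect Pairs

The next proposition plays the role of the spectral norm bound. The required false positive rate does not depend on $t$, which is what allows us to stop at constant depth.

**Proposition 5.5.** *Let $L=\lceil1/\eta\rceil$ and suppose $\delta\le(2L^2d^{4L})^{-1}$. W.h.p. there is a set $D_0$ of $o(n)$ vertices such that every set $S$ of off-diagonal pairs with both coordinates outside $D_0$ spans at most $(1+\eta)|S|$ edges of $\Gamma_0$.*

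*Proof.* Choose $m=2^r$ between $3\log_2n$ and $6\log_2n$, and put $R=(r+1)L+t+1=O(\log\log n)$. Let $D_0$ consist of the vertices whose $4R$-ball in $U$ contains a cycle. Counting paths that end in a cycle gives
$$\mathbb E|D_0|\le\sum_{a\le4R}\ \sum_{c\le8R+1}(2d)^{a+c}=(\log n)^{O(1)}.$$
We show that a set $S$ violating the proposition produces a certain witness, and then that w.h.p. there are no witnesses.

**A dense set branches often.** Take a minimal violating $S$. Every nonempty $W\subset S$ meets more than $(1+\eta)|W|$ edges of $\Gamma_0[S]$. So this graph has minimum degree at least two. It has no path of $L$ vertices of degree two, since such a path would meet at most $L+1\le(1+\eta)L$ edges.

Call a pair of degree at least three a *branch pair*. One exists, as the average degree exceeds two. Every non-backtracking walk from a branch pair reaches a branch pair again within $L$ steps.

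**Separating the two coordinates.** Let $(i,j)$ be a branch pair. We claim that it has a neighbor $(i',j')$ in $S$ for which the parts of $U$ beyond $i\to i'$ and beyond $j\to j'$, explored to distance $R$ from $i$ and $j$, are disjoint trees avoiding both $i$ and $j$.

If $i$ and $j$ are more than $2R$ apart in $U$, any neighbor will do. Otherwise both $R$-balls lie in a single tree, the $4R$-ball of $i$. By local injectivity, at most one link at $(i,j)$ moves $i$ toward $j$, and at most one moves $j$ toward $i$. A third link has the required property. This use of three branches is modeled on the dangling-tree arguments of [GM20, GLM24].

**The witness.** Follow the chosen link to the next branch pair. There, choose two onward links and follow each to the next branch pair. Continue for $r$ rounds of splitting. This traces out a subdivided binary tree $F$ with $m$ leaves and $2m-1$ segments, each of length at most $L$. So $F$ has at most $2mL$ edges and at most $L^{2m}$ possible shapes.

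The two coordinates map $F$ locally injectively into trees, so they embed $F$ in $G$ and in $G'$. At each leaf, the outward depth-$t$ trees in $G$ and $G'$ form a pair in $\mathcal A$. By the previous step, the two copies of $F$ and the $2m$ outward trees are vertex-disjoint, except that each outward tree is attached at its root. Call such a structure a *witness*.

**Counting witnesses.** For a rooted tree $a$, let $\iota(a)$ be its number of vertices at depth less than $t$. The first $t$ levels of a $\mathrm{Poi}(d)$ tree equal $a$ with probability
$$q(a)=\frac{d^{|a|-1}e^{-d\,\iota(a)}}{|\mathrm{Aut}(a)|}.$$

Fix a shape $F$ with $k$ edges, and pairs $(a_l,b_l)\in\mathcal A$ at its leaves. Since $\mathcal A$ is finite, the witness has $h=O(\log n)$ vertices. The number of ways to place it in $[n]$ is at most
$$n^{2(k+1)}\prod_{l=1}^m\frac{n^{|a_l|+|b_l|-2}}{|\mathrm{Aut}(a_l)|\,|\mathrm{Aut}(b_l)|}.$$

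Each required edge is present with probability $d/n$. Each vertex at depth less than $t$ in an outward tree must have no neighbor outside the witness in its own graph, which has probability $(1-d/n)^{n-h}$. By disjointness, all these requirements concern distinct vertex pairs, so they are independent.

The expected number of such witnesses is therefore at most $(1+o(1))\,n^2d^{2k}\prod_lq(a_l)q(b_l)$. Summing over leaf pairs and shapes gives at most
$$(1+o(1))\,n^2\big(L^2d^{4L}\mathcal Q(\mathcal A)\big)^m\le(1+o(1))\,n^22^{-m}=o(1).\qquad∎$$

### 5.5 Robustness

**Proposition 5.6.** *Given $t$ and $\delta$, there are $\Delta$ and $\rho>0$ for which the following holds w.h.p. For every $\rho$-corruption there is a set $D\supset D_0$ such that:*

1. *$\Delta|D|\le\delta n$, and $D$ meets at most $2\delta n$ edges of $G$;*
2. *$\Gamma$ and $\Gamma_0$ have the same edges at every pair with both coordinates outside $D$.*

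*Proof.* Let $b=\mathbb E[X\mathbf 1_{X>\Delta}]$ for $X\sim\mathrm{Poi}(d)$. W.h.p., the vertices of degree above $\Delta$ in $G$ have total degree at most $2bn$.

The stars selected in Step 1 are disjoint. Each one either contains a corrupted vertex or has a center of degree above $\Delta$ in $G$. So the set $W$ of corrupted vertices and star vertices has size at most $(\Delta+3)(\rho+2b)n$.

A vertex whose neighbors differ between $G$ and $H$ lies in $W$ or is adjacent to $W$ in one of these graphs. There are at most $(2\Delta+1)|W|+2bn$ such vertices. Put in $D$ every vertex within distance $t+1$ of them in $H$. Do the same for $H'$, and add $D_0$.

The edges of the pair graph at $(i,j)$, including the effect of clashes, depend only on the neighbor lists of vertices within distance $t+1$ of $i$ and $j$. This gives the second assertion. For the first,
$$\Delta|D|=O\big(\Delta^{t+5}(\rho+b)\big)n+o(n).$$
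Since $b$ decays faster than any power of $\Delta$, we can choose $\Delta$ and then $\rho$ so that this is at most $\delta n$ and $2b\le\delta$. Then $D$ meets at most $\Delta|D|+2bn\le2\delta n$ edges of $G$. ∎

### 5.6 Proof of Theorem 2.3

Assume $\epsilon\le1$, and put $\beta=\epsilon/24$ and $c=5d^2+2$. Choose $\ell$ satisfying (3), large enough that $\eta:=1/(48\ell)\le\gamma/4$. Choose $\delta\le\epsilon\eta/(20c)$ small enough for Proposition 5.5. Take $t,\mathcal A$ from Lemma 5.1, and $\Delta,\rho$ from Proposition 5.6.

**Bounding the objective.** For a fractional matching $x$, write $z_i=x_{ii}$ and $y=\sum_{i\ne j}x_{ij}$.

Pairs with a coordinate in $D$ have total mass at most $2|D|$, and degree at most $\Delta$ in $\Gamma$. Their links contribute at most $2\delta n$ to $\Phi(x)$. All other links of $\Gamma$ belong to $\Gamma_0$. Those meeting the diagonal are core links, with at most $5d^2\delta n$ exceptions.

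For the remaining links, write $\min(x_a,x_b)=\int_0^1\mathbf 1[x_a>\tau,\,x_b>\tau]\,d\tau$. Applying Proposition 5.5 to each level set bounds their total by $(1+\eta)y$. Hence
$$\Phi(x)\le\sum_{ii'\in E(K)}\min(z_i,z_{i'})-(1+2\eta)\sum_iz_i-\eta y+c\delta n.\tag{4}$$
For the indicator $x^*$ of $M^*$, Propositions 5.4 and 5.6 give
$$\Phi(x^*)\ge|E(K)|-(1+2\eta)|K|-c\delta n.\tag{5}$$

**Recovery.** Let $x$ be optimal. Put $u=\sum_{i\in K}(1-z_i)$ and
$$\Psi=\sum_{ii'\in E(K)}\big(1-\min(z_i,z_{i'})\big)-u.$$
Comparing (4) and (5) gives
$$\Psi+\sum_{i\notin K}z_i+\eta y\le2\eta u+2c\delta n.\tag{6}$$
Since $\min(a,b)=(a+b-|a-b|)/2$, we can write $\Psi$ as a sum of nonnegative terms:
$$\Psi=\sum_{i\in K}\Big(\frac{\deg_K i}{2}-1\Big)(1-z_i)+\frac12\sum_{ii'\in E(K)}|z_i-z_{i'}|.$$

For each vertex $i$ covered by (3), take a shortest path in $K$ to a nearest vertex $w$ of degree at least three. Then $1-z_i$ is at most $1-z_w$ plus the total variation of $z$ along the path. All vertices of the path other than $w$ have degree two. So each edge is used at most $2\ell$ times, and each $w$ at most $1+\ell\deg_Kw\le12\ell(\deg_Kw/2-1)$ times. Summing, and using (6),
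$$u\le12\ell\,\Psi+\beta n\le\frac u2+\frac{c\delta n}{2\eta}+\beta n.$$

Thus $u\le(2\beta+c\delta/\eta)n$. A second application of (6) gives
$$\|x-x^*\|_1=u+\sum_{i\notin K}z_i+y\le3u+\frac{2c\delta n}{\eta}\le\frac{\epsilon n}2.$$
Every element of $M\triangle M^*$ contributes at least $1/2$ to this norm, so $|M\triangle M^*|\le\epsilon n$.

**Distinguishing.** In the correlated model, (5) shows that the optimum is at least $(\gamma-2\eta-c\delta-o(1))n>\gamma n/4$.

Now let the graphs be independent. Propositions 5.5 and 5.6 still hold, since their proofs use only the marginal laws and independence across vertex pairs. There are $o(n)$ common edges, so Proposition 5.4 holds with $K$ empty. By (4), the optimum is at most $c\delta n<\gamma n/4$. ∎

## 6 Lower Bounds in the Sparse Model

We show that a vertex outside the core can be exchanged with many others at a controlled cost in likelihood. Exchanges of whole tree components were used in [GLM21] to rule out recovery outside the giant component. Here we also exchange trees hanging from the core.

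*Proof of Theorem 2.4.* For a permutation $\sigma$, let $I_\sigma$ be the graph of edges of $G$ that $\sigma$ maps to edges of $G'$. Given $(G,G')$, the posterior probability of $\sigma$ is proportional to $w^{|E(I_\sigma)|}$, where
$$w=(1+o(1))\frac{sn}{d(1-s)^2}.$$

Fix an integer $r$ and a constant $c>0$. Call a tree in $I_\sigma$ *small* if it has at most $r$ vertices, all of degree at most $r$ in $G$. Call $i$ *loose* under $\sigma$ if it belongs to a small tree $S$ such that:

- at most one further edge of $I_\sigma$ meets $S$;
- at least $cn$ components of $I_\sigma$ disjoint from $S$ are small trees isomorphic to $S$.

In the limit tree, a vertex outside the core has at most one infinite common branch. Also, each tree on at most $r$ vertices occurs as a small component with positive probability. By Fact 5.2, we can therefore choose $r$ and $c$ so that, under $\pi$, the expected number of vertices that are neither in $K$ nor loose is at most $\epsilon n$.

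Fix $(i,j)$. Suppose that $\sigma(i)=j$ and $i$ is loose under $\sigma$, and fix a tree $S$ as above. For each of the $cn$ components, let $\tau$ exchange it with $S$ along an isomorphism, and put $\sigma'=\sigma\circ\tau$. Then $\sigma'(i)\neq j$. All but at most one edge of $I_\sigma$ remain in $I_{\sigma'}$, so the posterior weight falls by a factor of at most $w$.

Each $\sigma'$ arises in at most $r^{3r}$ ways. Indeed, it determines $\tau(i)=(\sigma')^{-1}(j)$. We then recover $\tau$, and hence $\sigma$, by growing the two trees in parallel from $i$ and $\tau(i)$. There are at most $r$ choices for their size and $r^3$ choices at each step. Consequently,
$$\mathbb P[\pi(i)=j,\ i\text{ loose}\mid G,G']\le\frac{r^{3r}w}{cn}\,\mathbb P[\pi(i)\ne j\mid G,G'].$$
The prefactor is bounded. Summing over $(i,j)\in M$ and taking expectations proves the theorem. ∎

## A Robust Isomorphism

*Proof of Corollary 2.5.* First, $(d,1)$ is testable. The event that $T$ and $T'$ are infinite with identical generation sizes has $\mathcal P$-probability $\zeta>0$. It is $\mathcal Q$-null, because each successive nonempty generation agrees with conditional probability bounded away from one.

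Take the permutation to be the identity, and call the edited graph $\tilde G$. Choose $\beta>0$ so that w.h.p. any $\beta n$ vertices meet at most $\epsilon n/4$ edges of $G$. Each component of $G-K$ is a tree with at most one edge to $K$. Call the endpoint of that edge in $K$ its *anchor*. By Fact 5.2, there is an $r$ such that w.h.p. all but $\beta n/2$ vertices outside $K$ lie in such trees with at most $r$ vertices and with anchor, if any, of degree at most $r$.

Run Theorem 2.3 with accuracy $\epsilon'$, obtaining $M$. In either graph, a *piece* is a component of the unmatched vertices that is a tree on at most $r$ vertices, with at most one edge to the matched vertices. A piece of $G$ and a piece of $\tilde G$ are *equivalent* if some isomorphism between them, together with $M$, carries their attaching edges (if any) to each other. Pair up as many equivalent pieces as possible, extend $M$ accordingly, and complete it to a bijection arbitrarily.

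Call a vertex *spoiled* if it occurs in $M\triangle M^*$ or meets an edited edge. There are at most $2(\epsilon'+\rho)n$ spoiled vertices. If one of the trees above has no spoiled vertex or anchor, it is a piece in both graphs and is equivalent to itself. Each spoiled vertex affects at most $r$ of these trees. So for small $\epsilon'$ and $\rho$, the paired pieces and $M\cap M^*$ together cover all but $\beta n$ vertices.

Every unedited edge of $G$ between covered vertices is preserved. Hence at most $(\epsilon/4+\rho)n$ edges of $G$ are lost. The two edge counts differ by at most $\rho n$, so under our bijection the graphs differ in at most $(\epsilon/2+3\rho)n$ edges. This is at most $\epsilon n$ once $\rho\le\epsilon/6$. ∎
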